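# Unbounded Arnold Diffusion in the Elliptic Restricted Three-Body Problem for All Masses and Eccentricities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar elliptic restricted three-body problem with an arbitrary mass ratio and an arbitrary eccentricity in $(0,1)$. We prove that: (i) there are orbits along which the Jacobi energy drifts to infinity; (ii) every sequence of levels in a half-line of energies is followed by some orbit; (iii) the orbits following a given sequence form a set of Hausdorff dimension greater than $4$; (iv) every continuous stochastic process is a limit of energy paths issued from sets of positive measure. The proof uses no computer assistance. It does not give an estimate of the diffusion time.

## 1. Introduction

### 1.1 Motivation

Arnold [Ar] conjectured that his mechanism of instability is present in the three-body problem. A basic test case is the planar elliptic restricted three-body problem (PER3BP), with mass ratio $\mu$ and eccentricity $\varepsilon$. For $\varepsilon=0$ the Jacobi energy is conserved. The question is how far it can drift when $\varepsilon>0$.

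Capiński and Gidea [CG] gave a computer assisted proof of diffusion for $\mu=2.089\cdot10^{-4}$ and $0<\varepsilon\le1.6\cdot10^{-5}$, over an energy range of length $10^{-6}$. They also obtained symbolic dynamics, Hausdorff dimension greater than $4$, and Brownian limits. We prove statements of these four kinds for every $\mu$ and every $\varepsilon$, over an infinite range of energies.

### 1.2 Overview

Our orbits are almost parabolic and have large angular momentum $G$. The phase of the primaries at each pericenter passage acts as a control. Its effect is exponentially small, of size $e^{-G^3/3+O(G)}$.

The effect depends very strongly on the direction $\alpha$ of the parabola. We detect this by moving time to a complex contour on which the ellipses of the primaries collapse onto their focal segments. Meanwhile $\alpha$ precesses slowly. We use one extremal phase while the effect grows and the opposite one while it decays. This yields a net drift in each revolution of $\alpha$.

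At some passages the effect may be too weak to be used, and we do not prove transversality there. We show that such passages are few, and we cross them at a slightly negative energy without any control.

### 1.3 Related works

Delshams, Kaloshin, de la Rosa and Seara [DKRS] proved a drift of $G$ in a range $G\le c/\varepsilon$, for exponentially small $\mu$. The closest result to ours is by Guardia, Paradela and Seara [GPS]. It covers all $\mu\ne1/2$, for small $\varepsilon$ and $G\le\varepsilon^{-1/3}$. Unbounded growth for $\mu\neq1/2$ and all $\varepsilon$ was announced in the abstract of a 2022 talk on that work [P]. The paper [GPS] contains only the restricted statement, and we know of no written proof of the announced one. The later works [GP] on blenders and [GKMR] on Itô limits along resonances also assume small eccentricity.

Several of our ideas come from earlier work.

- Combining two scattering maps follows [Mk, DKRS, GPS]. Comparing them by averaging follows [GPS].
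- The variational reduction to a function of one phase is in the spirit of [An].
- Deducing exponential smallness from a transport equation follows [S, GMS].
- Theorem 4 is a quantitative form of the return lemmas of [Mo, GMSS].
- The propagation of arcs and the form of the stochastic statement are modelled on [CG].

## 2. Statement of the main theorem

### 2.1 Model

Identify the plane with $\mathbb C$. The primaries have masses $m_1=1-\mu$, $m_2=\mu$ and positions $z_j=\nu_j\rho(\phi)$, where $\nu_1=-\mu$, $\nu_2=1-\mu$ and
$$\rho(\phi)=\cos\phi-\varepsilon+i\sqrt{1-\varepsilon^2}\,\sin\phi,\qquad t=\phi-\varepsilon\sin\phi .$$
With $r=|z|$, the massless particle has Hamiltonian
$$H=K-V,\qquad K=\frac{|\dot z|^2}2-\frac1r,\qquad V=\sum_j\frac{m_j}{|z-z_j|}-\frac1r .$$
Let $\Phi_t$ be the flow in the $5$-dimensional extended phase space. Let $\mathcal G=\operatorname{Im}(\bar z\dot z)$ be the angular momentum, and put
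$$I=\mathcal G-H .$$
Thus $-I$ is the Jacobi energy. For $\varepsilon=0$ it is the first integral $H_0$ of [CG].

### 2.2 Main theorem

**Theorem 1.** *Let $\mu\in(0,1)$ and $\varepsilon\in(0,1)$. There are $I_*,C>0$ with the following properties.*

1. *(Diffusing orbits) For every $I^0\ge I_*$ there is an orbit starting at $I=I^0$ along which $I\to+\infty$ and $H\to0$. In particular $\mathcal G\to+\infty$.*

2. *(Symbolic dynamics) For every sequence $I^n\ge I_*$ there are an orbit and times $0\le t^0<t^1<\dots\to\infty$ with $I(t^n)=I^n$. On $[t^n,t^{n+1}]$ the value of $I$ stays within $C/\min(I^n,I^{n+1})$ of the interval with endpoints $I^n,I^{n+1}$. Moreover $r>I^2/4$ and $|H|<I^{-5}$ there.*

3. *(Hausdorff dimension) For each sequence in (2), the initial points of such orbits form a set of Hausdorff dimension strictly greater than $4$. The same holds for the orbits with $I\to\infty$.*

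4. *(Stochastic behavior) Let $(X_t)_{t\in[0,1]}$ be any process with continuous paths, for instance a Brownian motion with drift. For large $b$ there are a time $T_b$ and a set $\Omega_b$ of finite positive Lebesgue measure such that, under the normalized Lebesgue measure on $\Omega_b$,*
$$I\circ\Phi_{tT_b}-b\ \longrightarrow\ X_t\qquad(b\to\infty)$$
*in distribution on $C[0,1]$.*

**Remark 1.** The theorem includes the Neptune–Triton parameters of [CG], and equal masses. It concerns a different region of phase space from [CG] and does not contain that result. We obtain no bound on the diffusion time, whereas [CG] gives $O(1/\varepsilon)$. Our $I_*$ is neither explicit nor uniform as $\varepsilon\to0$, and in (4) the eccentricity is fixed.

Below, $c$ and $C$ are positive constants depending only on $\mu$ and $\varepsilon$, and $G$ is large. The symbol $o(1)$ refers to $G\to\infty$. We say that a piece of orbit is *at level $g$* if $|I-g|<C/g$, $r>I^2/4$ and $|H|<I^{-5}$ along it.

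## 3. Tools

### 3.1 Broken orbits

The Kepler parabola with asymptotic direction $\alpha$ and angular momentum $G$ is
$$z_0(u)=\tfrac12G^2e^{i\alpha}(s-i)^2,\qquad s+s^3/3=2u/G^3,$$
where $u$ is the time since pericenter. Near the pericenter write $e^{-i\alpha}z=w^2/2$ with $w$ near $-iG$, and put $v=\bar w$. Define a function $\Xi$ of position by
$$\frac1w+\frac1v=\frac{2s(\Xi)}{G\,(1+s(\Xi)^2)} .$$
Then $\Xi(z_0(u))=u$ and $|\nabla\Xi|\asymp G$.

A solution is *parabolic* if $r\to\infty$ and $K\to0$. Its *asymptotic data* are the limits of $\arg z$ and $\mathcal G$.

**Definition 1.** A *broken orbit* with parameters $(\xi,\alpha,G)$ is a pair of parabolic solutions, $z^-$ on $t\le0$ and $z^+$ on $t\ge0$, with asymptotic data of the form $a^-=(\alpha,G^-)$ and $a^+=(\alpha^+,G)$, such that for some number $\lambda$
$$z^-(0)=z^+(0),\qquad \Xi(z^\pm(0))=\xi,\qquad \dot z^-(0)-\dot z^+(0)=\lambda\nabla\Xi .$$

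**Lemma 1.** *For $|\xi|\le20$ there is an analytic family of broken orbits whose positions and velocities agree with those of $z_0(\xi+t)$ up to a relative error $O(G^{-4}\log G)$. The map*
$$(\xi,\alpha,G,h^-)\mapsto\big(z^-(0),\ \dot z^-(0)+h^-\nabla\Xi\big),\qquad|\xi|<16,\quad|h^-|<cG^{-2},$$
*is an analytic diffeomorphism onto an open subset $\mathcal N$ of the section $t\in2\pi\mathbb Z$.*

The proof is given in Sections 7.1 and 8.1. Thus $\xi$, $a^\pm$, $h^-$ and $h^+:=h^-+\lambda$ are functions on $\mathcal N$. The velocity of a point of $\mathcal N$ is also $\dot z^+(0)+h^+\nabla\Xi$. The triple $(\xi,a^-,h^-)$ is another coordinate system. We put $W^u(a)=\{h^-=0,\ a^-=a\}$, an analytic curve parametrized by $\xi$.

### 3.2 Arcs and transitions

An arc in $\mathcal N$ is an *entry arc* if $\xi$ takes on it all values in $[-12,12]$. It is an *exit arc of size $\eta$* if $h^+$ takes on it all values in $[-\eta,0]$.

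**Definition 2.** A *transition* from $a$ to $a'$ consists of a point $x\in W^u(a)$ with $|\xi|<12$ and a time $\tau\in2\pi\mathbb N$ such that:

- $\Phi_\tau(x)\in\mathcal N$, with $h^+=0$ and $a^+=a'$;
- $h^+\circ\Phi_\tau$ changes sign at $x$ along $W^u(a)$.

### 3.3 Interpolation by a flow

A function $\mathcal L(\alpha,G)$ *generates* the map $(\alpha,G-\mathcal L_\alpha)\mapsto(\alpha-\mathcal L_G,G)$. A Hamiltonian $J$ has equations $\dot\alpha=-J_G$, $\dot G=J_\alpha$. We use the following classical theorem.

**Theorem 2** ([N]; see also [BG, KP, GV]). *Let $\mathcal L$ be real analytic and $2\pi$-periodic in $\alpha$, with $|\mathcal L|\le\delta$ on $\{|\operatorname{Im}\alpha|<4,\ |G-G_0|<4\}$. For small $\delta$ there is a real analytic periodic function $J=\mathcal L+O(\delta^2)$ on $\{|\operatorname{Im}\alpha|<3,\ |G-G_0|<3\}$ whose time-one map differs from the map generated by $\mathcal L$ by $O(e^{-c/\delta})$ at real points with $|G-G_0|\le2$.*

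## 4. Master theorems

Put $d_0=2(1-\mu)\varepsilon$ and $d_\pi=2\mu\varepsilon$. These are the distances from the origin to the empty foci of the two ellipses.

**Theorem 3** (Splitting). *There is a function $L(\xi,\alpha,G)$, holomorphic for $|\xi|\le20$, $|\operatorname{Im}\alpha|,|\operatorname{Im}G|<5$ and large $\operatorname{Re}G$, periodic in $\alpha$ and real for real arguments, with the properties below. For real $\alpha,G$, let $\Delta(\alpha,G)=\max_\xi L-\min_\xi L$, over real $\xi$.*

**(S1)** *For real arguments, $\lambda=L_\xi$ and*
$$G^-=G-L_\alpha+O(G^C|\lambda|),\qquad \alpha^+=\alpha-L_G+O(G^C|\lambda|).$$

**(S2)** *$L(0,\alpha,G)=c_0G^{-3}+c_1(\alpha)G^{-5}+O(G^{-6})$, where $c_0>0$ and $c_1$ is a trigonometric polynomial with $c_1(\alpha+\pi)=-c_1(\alpha)$.*

**(S3)** *$|L(\xi,\alpha,G)-L(0,\alpha,G)|\le\exp\big(-\operatorname{Re}G^3/3+|\operatorname{Im}G^3|+C|G|\big)$.*

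**(S4)** *For real arguments, $L(\cdot,\alpha,G)$ takes all its values on every interval of length $7$, and $|L_\xi|\le C(\Delta+e^{-0.66G^3})$.*

**(S5)** *For $\alpha\in\{0,\pi\}$,*
$$\Delta(\alpha,G)\ge G^{-C}e^{-G^3/3+d_\alpha G},\qquad\text{while}\qquad \Delta(\pm\tfrac\pi2,G)\le G^Ce^{-G^3/3+\varepsilon G/2}.$$

The proof is given in Section 7.

**Theorem 4** (Return). *Let $x\in\mathcal N$ have $-e^{-G}\le h^+<0$. Its orbit makes one excursion at level $G$ and reaches its next pericenter after a time $\tau\asymp|h^+|^{-3/2}$, which is continuous in $x$. Let $t\in2\pi\mathbb Z$ satisfy $|t-\tau|\le15$. Then $x'=\Phi_t(x)\in\mathcal N$, and*
$$\xi(x')=t-\tau+o(1),\qquad \frac12\le\frac{h^-(x')}{h^+(x)}\le2,\qquad|a^-(x')-a^+(x)|\le G^C|h^+(x)| .$$
*Moreover $\|D\Phi_t(x)\|\le\tau^C$. If $h^+=0$, the orbit stays at level $G$ for all positive times.*

The proof is given in the Appendix.

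**Theorem 5** (Transitions). *There is a closed set $\mathcal K$ of asymptotic data, containing $(0,G)$ in its interior for all large $G$, with the following property. For each large integer $G_0$ there is a continuous function $g=G+O(1/G)$ on $\{|G-G_0|\le2\}$ such that, for every $a\in\mathcal K$ with $|G-G_0|\le1$ and each choice of sign, there is a transition at level $g(a)$ from $a$ to some $a'\in\operatorname{int}\mathcal K$ with*
$$e^{-G_0^3}\le\pm\big(g(a')-g(a)\big)\le e^{-G_0}.$$

The proof is given in Section 6.

## 5. Proof of the main theorem

### 5.1 Propagation of arcs

**Lemma 2.** *Fix a transition from $a$ to $a'$ of duration $\tau$, and $\delta'>0$. There are $\delta,\eta>0$ such that every entry arc on which $|a^--a|+|h^-|\le\delta$ has a subarc that $\Phi_\tau$ maps to an exit arc of size $\eta$ with $|a^+-a'|\le\delta'$. The orbits of this subarc stay at the level of the transition.*

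*Proof.* Choose a short subarc of $W^u(a)$ around $x$ on which $|a^+\circ\Phi_\tau-a'|<\delta'/2$, and at whose ends $h^+\circ\Phi_\tau$ has opposite signs. The entry arc has a subarc running over the same interval of $\xi$. For small $\delta$, the claim follows by continuity. ∎

By Theorem 5, finitely many transitions move the level from any large value to any other, monotonically up to $O(1/G)$. Here we keep the same $G_0$ until $|G-G_0|>3/4$, and then replace it by the integer nearest to $G$. We can also *wait* near a level for any number of transitions, by always choosing the sign that points toward it.

### 5.2 Proof of (1), (2) and (3)

Given $(I^n)$, we use the following plan. Move the level to the vicinity of $I^n$, and make it visit both $I^n-C'/I^n$ and $I^n+C'/I^n$, where $C'$ is a large constant. Then pass to $I^{n+1}$. Any orbit that follows this plan, with finite waits inserted, satisfies (2) by the intermediate value theorem. Taking $I^n=I^0+n$ gives (1).

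Fix $R$. By Lemma 2 and the compactness of $\mathcal K\cap\{G\le R\}$, finitely many transitions suffice in this range. More precisely, there is $\Lambda(R)\ge e^R$ such that the following holds for each $a$ in that set and each choice of sign and $G_0$. One of these transitions applies to all entry arcs with $|a^--a|+|h^-|\le\Lambda(R)^{-1/2}$. It produces exit arcs of size $1/\Lambda(R)$ with $a^+\in\mathcal K$. It changes the level in the chosen direction by at least $e^{-G_0^3}/2$ and at most $2e^{-G_0}$. Its derivative is at most $\Lambda(R)$.

Choose $(\xi,\alpha,G)$ in a small open set on which $G$ is close to $I^0$ and $a^+\in\operatorname{int}\mathcal K$. For each such choice, consider a short segment in $\mathcal N$ parametrized by $h^+\le0$ and ending at $h^+=0$. We construct nested families of closed parameter intervals, with numbers $\Lambda_{k+1}=\Lambda_k^{C_1}$ for a large constant $C_1$. Each interval of generation $k$ is mapped by the flow, with derivative at most $\Lambda_k$, to an exit arc of size $1/\Lambda_k$ on which $a^+\in\mathcal K$. We take $\Lambda_0$ large, and we wait before entering a range $G\le R$ until $\Lambda_k\ge\Lambda(R)$.

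Take an interval of generation $k$ and write $\Lambda=\Lambda_k$. Choose a subinterval whose image under $h^+$ is exactly $[-\Lambda^{-3},-\Lambda^{-4}]$. By Theorem 4, the next pericenter time varies on it by at least $c\Lambda^6$. Divide the subinterval into $\lceil\Lambda^2\rceil$ equal pieces. On one of them the pericenter time varies by at least $c\Lambda^4$, while $a^+$ varies by at most $G^C/\Lambda$.

This piece contains $\lceil\Lambda^3\rceil$ disjoint intervals, each of which becomes, at its own time in $2\pi\mathbb Z$, an arc in $\mathcal N$ running from $\xi=-14$ to $\xi=14$. In each of them choose an entry arc with $|\xi|\le12$, and apply the transition required by the plan. The resulting intervals form generation $k+1$. By Theorem 4, if $C_1$ is large, the derivative bound holds with $\Lambda_{k+1}$ and these intervals are at least $1/\Lambda_{k+1}$ apart.

Every point of the resulting Cantor set follows the plan. This proves (1) and (2).

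If each interval of generation $k-1$ contains $n_k$ intervals separated by gaps of at least $\delta_k$, with $\delta_k$ decreasing, then the Cantor set has dimension at least
$$\liminf_k\ \frac{\log(n_1\cdots n_{k-1})}{-\log(n_k\delta_k)}$$
by [F, Chapter 4]. In our case this is at least $3/C_1^2$.

The segments form a three-parameter family. By the slicing inequality [F, Chapter 7], our points form a set of dimension at least $3+3/C_1^2$ in the section. Flowing backward for a short time preserves (2) and adds one dimension. This proves (3). ∎

### 5.3 Proof of (4)

Let $\psi\in C[0,1]$ with $|\psi|\le b/2$. By Section 5.1 there are a finite chain of transitions $a_0\to\dots\to a_m$ and times $0=t_0<t_1<\dots<t_m<t_{m+1}=1$ such that the level of $a_j$ is within $C/b$ of $b+\psi(t)$ on $[t_j,t_{j+1}]$.

Choose the tolerances in Lemma 2 backward along the chain, taking each $\delta'$ to be half of the next $\delta$. By Theorem 4, an exit arc of given size has, for every sufficiently large $N$, a subarc that becomes an entry arc after time $2\pi N$. On this entry arc $h^-$ and the change of asymptotic data are as small as we wish.

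Hence, for every large $T$, we can make the $j$-th transition occur at time $t_jT+O(1)$, and finish with $h^+=0$. The resulting orbit satisfies
$$|I(tT)-b-\psi(t)|<C/b\qquad\text{for }t\in[0,1].$$
The same inequality holds on an open set of initial conditions.

Now choose finitely supported laws on $\{|\psi|\le b/2\}$ that converge to the law of $X$ as $b\to\infty$. For each $b$, take a time $T_b$ that works for all paths in the support. In the corresponding open sets, choose disjoint subsets whose measures are proportional to the weights of the paths. Let $\Omega_b$ be their union. The law of $I\circ\Phi_{tT_b}-b$ is then within Prokhorov distance $C/b$ of the chosen law. ∎

## 6. Existence of transitions

In this section we prove Theorem 5.

### 6.1 The integrable approximation

Let $S$ be the map generated by $L(0,\cdot,\cdot)$. By (S2), Theorem 2 applies to $L(0,\cdot,\cdot)-c_0G_0^{-3}$ with $\delta=O(G_0^{-4})$. We obtain a function $J=L(0,\cdot,\cdot)+O(G_0^{-8})$ whose time-one map agrees with $S$ up to $O(e^{-cG_0^4})$.

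Define the level $g$ by $J=c_0g^{-3}$. For $|\operatorname{Im}\alpha|\le1$, the level curves of $J$ and the motion on them satisfy
$$G=g+\frac{c_1(\alpha)}{3c_0g}+O(g^{-2}),\qquad\dot\alpha=3c_0g^{-4}(1+o(1)).\tag{6.1}$$

For $a=(\alpha,G)$, let $G'=G+O(G^{-5})$ be the second coordinate of $S(a)$. Put
$$m_\xi(a)=L(\xi,\alpha,G')-L(0,\alpha,G'),\qquad\omega(a)=\Delta(\alpha,G'),\qquad\mathcal K=\{\omega(a)\ge e^{-G^3/2}\}.$$
The set $\mathcal K$ does not depend on $G_0$. By (S5) it contains $(0,G)$ in its interior.

Fix $a\in\mathcal K$ and write $g=g(a)$. Let $\Gamma(\sigma)$ be the trajectory of $J$ with $\Gamma(0)=a$. Its period is $\Sigma\asymp g^4$. Put
$$M(\xi,\sigma)=m_\xi(\Gamma(\sigma)),\qquad\omega(\sigma)=\omega(\Gamma(\sigma)),\qquad\mathcal A=\max_\sigma\omega(\sigma).$$
By (S3) and (6.1), the quantity $\mathcal E=e^{-g^3/3+Cg}$ bounds $m_\xi$ in a complex $1/g$-neighborhood of $\Gamma$. It also bounds $M$ on the strip $|\operatorname{Im}\sigma|\le cg^4$.

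**Lemma 3.**

*(a) $\mathcal A\ge e^{-g^3/3}$ and $\min\omega\le\mathcal A/10$.*

*(b) $|M_\sigma|\le C\mathcal Ag^{-3}$ and $|M_{\sigma\sigma}|\le C\mathcal Ag^{-6}$ for real arguments.*

*(c) Fewer than $n_0=\lceil g^{5/4}\rceil$ integers $k\in[0,2\Sigma]$ satisfy $\omega(k)\le e^{-0.4g^3}$.*

*Proof.* (a) By (6.1) and (S2), the values of $G'^3/3$ at $\alpha$ and $\alpha+\pi$ have mean $g^3/3+O(1)$. Also $d_0+d_\pi=2\varepsilon$. Taking geometric means in (S5) gives
$$\mathcal A\ge g^{-C}e^{-g^3/3+\varepsilon g},\qquad\min\omega\le g^Ce^{-g^3/3+\varepsilon g/2}.$$

(b) We have $|M|\le\mathcal A$ for real $\sigma$, and $\mathcal E/\mathcal A\le e^{Cg}$. The three lines theorem gives $|M|\le C\mathcal A$ for $|\operatorname{Im}\sigma|\le g^3$. Now apply Cauchy's estimates.

(c) Choose real $\xi,\sigma_*$ with $|M(\xi,\sigma_*)|\ge\mathcal A/2$ and $\sigma_*\in[0,\Sigma]$. Map the strip conformally to the unit disc, sending $\sigma_*$ to $0$. If there were $n_0$ such integers, their images would lie in a fixed disc of radius $r_0<1$, at mutual distances at least $cg^{-4}$.

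The Lagrange polynomial $\Pi$ of $M(\xi,\cdot)$ at these points satisfies, on the unit disc,
$$|\Pi|\le n_0(Cg^4)^{n_0}e^{-0.4g^3}\le e^{-0.39g^3}.$$
Dividing $M-\Pi$ by the Blaschke product with these zeros gives
$$\mathcal A/2\le e^{-0.39g^3}+2r_0^{n_0}\mathcal E .$$
This contradicts (a). ∎

### 6.2 Strong and weak passages

By Lemma 3(c), choose an integer $n\in[\Sigma,\Sigma+4n_0]$ such that $\omega(n-1)$ and $\omega(n)$ exceed $e^{-0.4g^3}$.

Put $Q=e^{g^{3/2}}$. The interval $[e^{-0.6g^3},e^{-0.55g^3}]$ contains more than $n_0$ disjoint intervals of the form $[\theta/Q,\theta Q]$. Choose one that contains no value $\omega(k)$ with $0\le k\le n$. Call $k$ *strong* if $\omega(k)>\theta Q$, and *weak* if $\omega(k)<\theta/Q$. The indices $0$ and $n-1$ are strong, and fewer than $n_0$ indices are weak.

Consider an orbit starting on $W^u(a)$. Let $\xi_k,a_k^\pm,h_k^\pm$ be its coordinates at its $k$-th pericenter passage. Suppose that all earlier passages satisfy
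$$|h^-_j|\le\theta,\qquad-\theta\le h^+_j<0.\tag{6.2}$$
By (S1) and Theorem 4, each of them changes the incoming data by the time-one map of $J$, up to $O(g^C\mathcal E)$. That map has Lipschitz constant $1+O(g^{-4})$. So by induction $|a_k^--\Gamma(k)|\le g^C\mathcal E$. Since $g^C\mathcal E^2\ll e^{-0.65g^3}$, (S1) gives
$$h_k^+-h_k^-=M_\xi(\xi_k,k)+O(e^{-0.65g^3}).\tag{6.3}$$

The map generated by $L(\xi,\cdot,\cdot)$ is $S$ composed with the time-one map of $m_\xi$, up to $O(g^C\mathcal E^2)$. The latter map changes $J$ by minus the derivative of $m_\xi$ along the flow of $J$, up to the same error. Hence, if $|h_k^\pm|\le\theta$,
$$J(a_k^+)-J(a_k^-)=-M_\sigma(\xi_k,k)+O(g^C\theta).\tag{6.4}$$
Under (6.2), Theorem 4 lets us replace $a_k^+$ by $a_{k+1}^-$ in this formula.

Let $M^+(\sigma)$ and $M^-(\sigma)$ be the maximum and the minimum of $M(\cdot,\sigma)$.

**Lemma 4.** *For any signs $\varsigma_0,\dots,\varsigma_{n-1}$ there is a transition from $a$, consisting of $n$ passages, that satisfies (6.2) for $j<n-1$, satisfies $|h_{n-1}^-|\le\theta$, and has*
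$$|M(\xi_k,k)-M^{\varsigma_k}(k)|\le100\theta\qquad(0\le k<n).\tag{6.5}$$

*Proof.* We show by induction that, for each strong $k<n$, some subarc of $W^u(a)$ becomes an entry arc at passage $k$, with $|h_k^-|\le\theta$, and with (6.2) and (6.5) valid at earlier passages. This is clear for $k=0$.

Let $k$ be strong. By (S4), the prescribed extremum is attained at a point of $[-4,4]$. Take the maximal interval around this point on which (6.5) holds. Since $\omega(k)>100\theta$, it extends less than $7$ to either side. By the mean value theorem, $M_\xi(\cdot,k)$ takes on it values above $10\theta$ and below $-10\theta$.

Restrict to a subarc on which $\xi_k$ runs over this interval. By (6.3), $h_k^+$ takes all values in $[-\theta,\theta]$ on the subarc.

If $k=n-1$, then $h_k^+$ is an analytic function of the parameter on $W^u(a)$ and takes both signs. A zero at which it changes sign is the required transition.

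If $k<n-1$, restrict further so that the range of $h_k^+$ is exactly $[-\theta Q^{-1/4},-\theta Q^{-1/2}]$. We make no selection at the weak passages that follow, and we read their coordinates at the section time nearest to the pericenter. There (6.5) is automatic, and $|h^+-h^-|\le C\theta/Q$ by (6.3) and (S4).

Since $4^{n_0}=Q^{o(1)}$, Theorem 4 shows inductively that, up to the next strong passage, $h^\pm$ remain negative and equal $h_k^+Q^{o(1)}$. So (6.2) holds. The time needed to reach the next strong passage is continuous along the subarc and equals $|h_k^+|^{-3/2}Q^{o(1)}$. Its values at points where $h_k^+$ is extremal differ by a factor $Q^{3/8+o(1)}$. Therefore some further subarc becomes an entry arc at that passage. ∎

### 6.3 The drift

Suppose $\varsigma_k=+$. By (6.5), Lemma 3(b) and $\theta\ll\mathcal Ag^{-6}$,
$$M^+(k\pm1)\ge M(\xi_k,k\pm1)\ge M^+(k)\pm M_\sigma(\xi_k,k)-C\mathcal Ag^{-6}.$$
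So $M_\sigma(\xi_k,k)$ lies between $M^+(k)-M^+(k-1)$ and $M^+(k+1)-M^+(k)$, up to $O(\mathcal Ag^{-6})$.

Consequently, the sum of $M_\sigma(\xi_k,k)$ over a block of indices with sign $+$ equals the increment of $M^+$ across the block, up to $O(\mathcal Ag^{-2})$. The same holds for the sign $-$ and $M^-$.

Let $\sigma_1$ and $\sigma_2$ be points of $\mathbb R/\Sigma\mathbb Z$ where $\omega=M^+-M^-$ is smallest and largest. Choose the sign $+$ on the arc from $\sigma_1$ to $\sigma_2$, and $-$ on the complementary arc. The at most $4n_0$ passages beyond one period contribute $o(\mathcal A)$. Summing (6.4), the endpoint $a'$ of the transition satisfies
$$J(a')-J(a)=-\big(\omega(\sigma_2)-\omega(\sigma_1)\big)+o(\mathcal A).$$
By Lemma 3(a), this has modulus between $\mathcal A/2$ and $2\mathcal A$. Exchanging the two signs reverses its sign. Thus $|g(a')-g(a)|\asymp g^4\mathcal A$, which gives the required bounds.

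Finally, $a'$ is within $g^C\mathcal E$ of $\Gamma(n)$. Hence $\omega(a')\ge\frac12e^{-0.4g^3}$ and $a'\in\operatorname{int}\mathcal K$. The transition is at level $g$ by (6.1) and Theorem 4. ∎

## 7. Exponentially small splitting

In this section we prove Theorem 3. We write $\ell=\log|G|$, and we write $G$ for $|G|$ in estimates.

### 7.1 Complex broken orbits

Rotate the plane by $-\alpha$ and put
$$z=\frac{w^2}2,\qquad\bar z=\frac{v^2}2,\qquad r=\frac{wv}2,\qquad\dot z=\frac{2q}v,\qquad\dot{\bar z}=\frac{2p}w .$$
We treat $w,v,p,q$ as independent complex variables. The Liouville form is $p\,dw+q\,dv$, and
$$K=\frac{pq-1}r,\qquad V=\frac1r\Big(\sum_jm_j\Big(1-\frac{z_j}z\Big)^{-1/2}\Big(1-\frac{\bar z_j}{\bar z}\Big)^{-1/2}-1\Big).$$
Here $z_j=\nu_je^{-i\alpha}\rho(\phi)$ and $\bar z_j=\nu_je^{i\alpha}\rho(-\phi)$, and we use principal branches.

Introduce $\gamma=(vq-w/q)/2i$ and $T(w)=w^2(w+3iG)/6$. Then
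$$v=\frac w{q^2}+\frac{2i\gamma}q,\qquad p=\frac{1+Kr}q,\qquad\mathcal G=\gamma-\frac{wKr}{2iq}.$$
Hamilton's equations become
$$\dot K=\frac{qV_w+pV_v}r,\quad\ \dot q=\frac Kv+V_v,\quad\ 2i\dot\gamma=K+\Big(v+\frac w{q^2}\Big)\dot q,\quad\ \frac d{dt}T(w)=\frac{q(w+2iG)}v.\tag{7.1}$$

We solve them along the line $\phi=\phi_0+x$, $x\in\mathbb R$, with the break at $t_0=t(\phi_0)$. The reference parabola is
$$w_0=G(s-i),\qquad v_0=G(s+i),\qquad p=q=1,\qquad s=s(u),\qquad u=\xi+t-t_0 .$$
It satisfies $T(w_0)=u-iG^3/3$. The function $s(u)$ is holomorphic off the two rays $\pm i[1,\infty)G^3/3$. Its values lie in the region $(\operatorname{Im}s)^2<1+(\operatorname{Re}s)^2/3$.

Define $\chi>0$ by $\varepsilon\cosh\chi=1$. The key identity is
$$\rho(y+i\chi)=\varepsilon(\cos y-1)\qquad(y\in\mathbb R).\tag{7.2}$$

**Admissible parameters.** Fix large constants $W$ and $C_*$, and put $D=\operatorname{Re}G^3/3-\operatorname{Im}\xi$. We assume $|\operatorname{Re}\xi|\le W$, $\operatorname{Im}\xi\ge-\operatorname{Re}G^3/6$, and one of the following:

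- **(A)** $|\operatorname{Im}\alpha|,|\operatorname{Im}G|\le5$, $\ |\operatorname{Im}\phi_0|\le\chi+1$, and $D\ge C_*|G|+|\operatorname{Im}G^3|$.
- **(B)** $G$ is real, $\operatorname{Im}\phi_0=\chi$, $\alpha=\pm\pi/2$, and $D\ge\varepsilon G/2$.
- **(C)** $G$ is real, $\operatorname{Im}\phi_0=\chi$, $\alpha\in\{0,\pi\}$, and $D\ge d_\alpha G+C_*$.

Put $A=|w_0|$, $B=|v_0|$ and $A_0=A|_{x=0}$. Since $t-t_0=x+O(1)$, the formula for $T(w_0)$ gives
$$A\ge c,\qquad B\asymp G+A,\qquad A^2B\asymp D+|x|,\qquad A_0\le CG .$$
Also $|w_0^2+v_0^2|\asymp G^2$ at $x=0$, because $s$ is bounded there and stays away from $\pm1$.

**Estimates for the potential.** Call the *near zone* the set of $x$ where $|z_0|\le R$, with $R$ a constant much larger than $\sup|z_j|$. It is empty in case (A) if $C_*$ is large. In the near zone $|x|\le CG$, and
$$z_0=\frac{T(w_0)}{iG}+O(1/G),\qquad\frac{dz_0}{du}=\frac{1+O(1/G)}{iG}.$$
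We claim that, in this zone, the distance from $z_0$ to the segments $[0,z_j]$ is at least $c\varrho$, where
$$\varrho=\frac{1+|x|}G+1+\cos(\operatorname{Re}\phi).$$

In case (B), the $z_j$ are purely imaginary by (7.2), while $\operatorname{Re}z_0\le-\varepsilon/2+o(1)$.

In case (C), one $z_j$ is nonnegative and the other equals $-d_\alpha+\frac12d_\alpha(1+\cos\operatorname{Re}\phi)$. Let $\xi_*=iG^3/3-id_\alpha G+O(1)$ be the value of $u$ at which $z_0=-d_\alpha$. Then
$$z_0+d_\alpha=(1+O(1/G))\,\frac{u-\xi_*}{iG},\qquad\operatorname{Im}(u-\xi_*)\le-1.\tag{7.3}$$
So $z_0+d_\alpha$ has modulus at least $c(1+|x|)/G$, and makes an angle at least $\pi/2-o(1)$ with the positive axis. This proves the claim.

Put $\varpi=\varrho^{-3/2}$ in the near zone and $\varpi=1$ outside it. Outside the near zone the dipole terms of $V$ cancel, since $\sum m_j\nu_j=0$. Hence
$$|V|\le C\varpi A^{-5}B^{-1},\qquad|V_w|\le C\varpi A^{-6}B^{-1},\qquad|V_v|\le C\varpi A^{-5}B^{-2}.\tag{7.4}$$
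These bounds hold when $|w-w_0|\le cA$ and $|v-v_0|\le cB$, provided also $|z-z_0|\le c\varrho$ in the near zone.

Over one period in the near zone, $\int\varrho^{-3/2}dx\le CG/(1+|x|)$. So the integral over the whole zone is at most $CG\ell$. Together with $A^2B\asymp D+|x|$, this gives, for $m>2$ and $n\ge1$,
$$\int A^{-m}B^{-n}dx\le CA^{2-m}B^{1-n},\qquad\int\varpi A^{-m}B^{-n}dx\le C\ell A^{2-m}B^{1-n}.\tag{7.5}$$
The integrals run from $x$ to infinity, away from $0$.

Write $[f]=f(0^+)-f(0^-)$. The conditions of Definition 1 now read $q(-\infty)=1$, $\gamma(+\infty)=G$ and, at $x=0$,
$$[w]=[v]=0,\qquad w^2[p]=v^2[q],\qquad\frac1w+\frac1v=\frac1{w_0}+\frac1{v_0}.\tag{7.6}$$
Put $\beta=\ell A_0^{-3}/G$, so that $\beta\le C\ell/G$.

**Lemma 5.** *Let $1\ll C_1\ll C_2\ll C_3$ and let $G$ be large. For admissible parameters, (7.1) has a unique pair of solutions on $x\le0$ and $x\ge0$ satisfying these conditions and*
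$$|K|\le\frac{C_1\ell}{A^5B},\qquad|q-1|\le C_2\beta,\qquad|\gamma-G|\le C_2\beta G,\qquad|T(w)-T(w_0)|\le C_3\beta(|x|+A_0^3).\tag{7.7}$$
*The pair depends holomorphically on the parameters. It is a real broken orbit when they are real.*

*Proof.* The inequalities (7.7) define a ball in a Banach space of functions $(K,q,\gamma,T(w))$, continuous on each half-line. In this ball $w/w_0$ and $v/v_0$ are $1+O(C_3\beta)$. In the near zone,
$$|z-z_0|\le CC_3\ell(1+|x|)/G^2\le CC_3(\ell/G)\varrho .$$
So (7.4) applies. Also $|p|\le C(1+C_1\ell A^{-4})$.

We define a map on the ball, evaluating the right sides of (7.1) at the given functions. In this proof $C$ does not depend on the $C_i$.

*Step 1.* Obtain the new $K$ by integrating from $\pm\infty$. By (7.4) and (7.5), its modulus is at most
$$C\ell\big(A^{-5}B^{-1}+A^{-4}B^{-2}+C_1\ell A^{-8}B^{-2}\big)\le C\ell A^{-5}B^{-1}.$$
Likewise, $\int|\dot q||dt|\le CC_1\beta$ and $\int|\dot\gamma||dt|\le CC_1\beta G$. Obtain $q$ on $x\le0$ and $\gamma$ on $x\ge0$ by integrating from their prescribed values at infinity.

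*Step 2.* The momentum condition in (7.6) is equivalent to
$$[q]=\frac{w^2r\,[K/q]}{v^2+w^2/(q(0^+)q(0^-))}.$$
Evaluate the right side at the given functions, taking $w,v$ at $0^+$. It is $O(C_1\ell A_0^{-2}G^{-2})=O(C_1\beta)$. This determines $q(0^+)$.

*Step 3.* Insert $v=w/q^2+2i\gamma/q$, with the new $q(0^+)$ and $\gamma(0^+)$, into the last equation of (7.6). Its derivative in $w$ has modulus comparable to $A_0^{-2}$, and its residual at $w_0$ is $O(C_1\beta/G)$. So it determines a common value $w(0)=w_0+O(C_1\beta A_0^2/G)$. Thus $T(w(0))-T(w_0)=O(C_1\beta A_0^3)$. The equation $[v]=0$ then gives $\gamma(0^-)=G+O(C_1\beta G)$.

*Step 4.* Obtain $q$ on $x\ge0$, $\gamma$ on $x\le0$, and $T(w)$ on both half-lines by integrating from $x=0$. The last equation of (7.1) has right side $1+O(C_2\beta)$.

The new functions satisfy (7.7) with $C_1,C_2,C_3$ replaced by $C,CC_1,CC_2$. So the map is holomorphic and sends the ball into the concentric ball ten times smaller. By Cauchy's estimate it is a contraction there. This gives existence, uniqueness and holomorphic dependence.

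For real parameters, $A\asymp B$ and $A_0\asymp G$. Conjugating and exchanging $(w,p)$ with $(v,q)$ gives another solution, which satisfies (7.7) with larger constants. By uniqueness the two solutions coincide. ∎

For $\phi_0=0$ and bounded $\xi$ we have $\beta\asymp\ell G^{-4}$. This proves the first assertion of Lemma 1.

### 7.2 The generating function

We have $q(+\infty)=e^{i(\alpha^+-\alpha)/2}$. Define
$$L(\phi_0,\xi,\alpha,G)=\int(V-3K-wV_w-vV_v)\,dt-[pw+qv]-G(\alpha^+-\alpha).$$
The integral converges absolutely. The function in Theorem 3 is the restriction to $\phi_0=0$.

The first two terms are the action $\int p\,dw+q\,dv-H\,dt$, integrated by parts, with the terms $pw+qv$ at infinity dropped. Their first variation therefore consists of a corner term, the explicit variation of $V$, and the boundary term $-(w\,\delta p+v\,\delta q)|_{-\infty}^{+\infty}$.

At infinity $wKr\to0$, and so do its derivatives in the parameters, by Cauchy's estimate. Hence $w\,\delta p+v\,\delta q\to2i\gamma\,\delta q/q$. The boundary term thus equals $G\,\delta(\alpha^+-\alpha)$.

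At the corner, $-[p]\,dw-[q]\,dv=\lambda\,d\Xi$. Since $H$ is bilinear in $(p,q)$ up to a function of position,
$$-[H]=-[K]=\lambda\Theta,\qquad\Theta:=\tfrac12\big(\dot\Xi(0^-)+\dot\Xi(0^+)\big).$$
Altogether,
$$\delta L=\lambda(\delta\Xi-\Theta\,\delta t_0)+\int\delta V\,dt-(\alpha^+-\alpha)\,\delta G.\tag{7.8}$$
Here $\delta\Xi=\delta\xi+O(G^C)\,\delta G$.

The derivative $V_\alpha$ is the torque. Its integral is $G-G^-$ minus the jump of $\mathcal G$, and this jump is $O(G^C|\lambda|)$. So (7.8) proves (S1). It also gives the exact transport equation
$$\partial_{\phi_0}L+\Theta\,t'(\phi_0)\,\partial_\xi L=0.\tag{7.9}$$

We have $\frac d{dt}(1/w+1/v)=-(q/w^2+p/v^2)/r$. By (7.7), the expression in parentheses differs from $w_0^{-2}+v_0^{-2}$ by
$$O(\beta A_0^{-2}+\ell A_0^{-4}G^{-2})=O(\beta A_0^{-2}).$$
Since $|w_0^{-2}+v_0^{-2}|\asymp A_0^{-2}$, we get
$$\Theta=1+O(\beta),\qquad|L_\xi|\le C\ell/G.\tag{7.10}$$

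**Proof of (S2).** Multiply $V$ by $\kappa\in[0,1]$. The construction is uniform in $\kappa$, and $L=0$ for $\kappa=0$. By (7.8), $\partial_\kappa L=\int V\,dt$ along the broken orbit. Therefore
$$L(0,0,\alpha,G)=\int V(z_0(t),t)\,dt+O(\ell G^{-7}).$$
One integration by parts replaces $V$ by its time average, with error $O(G^{-6})$.

In the Legendre expansion of this average, the term of degree $k\ge2$ contributes $G^{1-2k}$ times a trigonometric polynomial in $\alpha$. This polynomial is multiplied by $(-1)^k$ when $\alpha$ is replaced by $\alpha+\pi$.

In terms of the true anomaly $f$ of the parabola, $r^{-3}dt=G^{-3}(1+\cos f)\,df$. Since $\int_{-\pi}^\pi(1+\cos f)e^{\pm2if}df=0$, the term $k=2$ is independent of $\alpha$. It equals $c_0G^{-3}$, where $c_0=\frac\pi2\mu(1-\mu)\langle|\rho|^2\rangle>0$ and the brackets denote the time average. ∎

### 7.3 Upper bounds

The functions $L$ and $\Theta$ are real for real parameters. By reflection in all the variables, they extend in case (A) to the mirror range of negative $\operatorname{Im}\xi$, with (7.9) and (7.10) still valid.

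Fix $\alpha$ and $G$, and put $f(\xi)=L(i\chi,\xi,\alpha,G)$. The function $L$ is $2\pi$-periodic in $\phi_0$. Following the characteristics of (7.9) over one period gives
$$f\circ P=f,\qquad P(\xi)=\xi+2\pi+O(\beta).$$
By Cauchy's estimate, $P'=1+O(\beta)$ as well.

Let $y_1<y<y_2$ be the available range of $y=\operatorname{Im}\xi$, shortened by a constant. For $y\ge0$ we have $\beta\asymp\ell G^{1/2}D^{-3/2}$ with $D\ge cG$, and the estimate for $y\le0$ is symmetric. Hence
$$\sup\beta=o(1),\qquad\int\beta\,dy=O(\ell).$$

**Lemma 6.** *There is a function $\zeta$ with $\zeta(0)=0$ and $\zeta\circ P=\zeta+2\pi$ such that:*

- *$\zeta(\xi)-\xi$ oscillates by $o(1)$ on regions of bounded size;*
- *$\operatorname{Im}\zeta=\operatorname{Im}\xi+O(\ell)$;*
- *$f=F\circ\zeta$, with $F$ holomorphic and $2\pi$-periodic.*

*Proof.* The map $x+iy\mapsto iy+x(P(iy)-iy)/2\pi$, for $0\le x\le2\pi$, identifies a flat cylinder with the quotient of the strip by $P$. Its Beltrami coefficient is $O(\beta(y))$. Extend the coefficient by zero to $\mathbb C/2\pi\mathbb Z$, and let $\zeta$ solve the Beltrami equation, fixing $0$ and both ends [Ah]. Transfer $\zeta$ to the strip, and extend it by $\zeta\circ P=\zeta+2\pi$. Then $f$ is a holomorphic function of $\zeta$.

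The dilatation tends to $1$ uniformly. The first property therefore follows from the compactness of normalized quasiconformal maps [Ah].

By the length–area inequality, the image of the cylinder between heights $y$ and $y'$ has conformal height $y'-y+O(\int\beta\,dy)$. Its boundary curves are horizontal up to $o(1)$. This gives the second property. ∎

Expand $F=\sum_kF_ke^{-ik\zeta}$. By (7.10), $F$ has bounded oscillation on horizontal circles near both ends. So for $k\ge1$,
$$|F_k|\le Ce^{-k(y_2-C\ell)},\qquad|F_{-k}|\le Ce^{-k(|y_1|-C\ell)}.\tag{7.11}$$

Transport along the segment from $\phi_0=0$ to $\phi_0=i\chi$ gives, for bounded $\xi$,
$$L(0,\xi,\alpha,G)=F\big(\xi+t(i\chi)+o(1)\big).$$
In case (A) we may take $y_2=-y_1=\operatorname{Re}G^3/3-|\operatorname{Im}G^3|-C|G|$. Then (7.11) proves (S3).

Now let $\alpha$ and $G$ be real. The harmonics with $|k|\ge2$ contribute $O(e^{-0.66G^3})$. The function $L(0,\xi,\alpha,G)$ is real for real $\xi$. Integrate it against $e^{\pm i\xi}$ over $[0,2\pi]$ and compare the two conjugate results. This gives $|F_{-1}|\le C|F_1|+Ce^{-0.66G^3}$, and then
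$$c|F_1|-Ce^{-0.66G^3}\le\Delta\le C|F_1|+Ce^{-0.66G^3}.\tag{7.12}$$
The upper bound also holds for the oscillation over bounded complex $\xi$. Cauchy's estimate then gives the inequality in (S4).

Transport over a real period shows that $L(0,\cdot,\alpha,G)$ is invariant under a real map $\xi\mapsto\xi+2\pi+o(1)$. This gives the other assertion of (S4).

In case (B) we may take $y_2=G^3/3-\varepsilon G/2-C$. Then (7.11) and (7.12) give the upper bound in (S5).

### 7.4 The lower bound

Consider case (C), with $\phi_0=i\chi$ and $\xi-\xi_*$ bounded. Then $A_0\asymp1$ and $\beta\asymp\ell/G$. By Section 7.2,
$$\Theta f'(\xi)=-[K]=\int\frac{qV_w+pV_v}r\,dt .$$

By (7.4) and (7.5), the term containing $V_v$ contributes $O(\ell^2G^{-2})$. The other term is $\dot zV_z$, and the integral of its majorant is $O(\ell/G)$. The distance from the broken orbit to the parabola is a fraction $O(\ell/G)$ of the size of the domain on which (7.4) holds. Schwarz's lemma and (7.10) therefore give
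$$f'(\xi)=\mathcal M(\xi)+O(\ell^2G^{-2}),\qquad\mathcal M(\xi)=\int\dot z_0\,V_z(z_0,\bar z_0,t)\,dt .$$
By Cauchy's estimate, $f''=\mathcal M'+o(1/G)$.

The integrand of $\mathcal M'$ is
$$\dot z_0^2V_{zz}+\ddot z_0V_z+\dot z_0\dot{\bar z}_0V_{z\bar z}.$$
Outside the near zone it is $O(A^{-9}B^{-3})$, and contributes $O(G^{-2})$. In the near zone, the last two terms are $O(G^{-4}\varrho^{-3/2})$, and contribute $O(\ell G^{-3})$. In the first term, everything except the primary that reaches $-d_\alpha$ contributes $O(G^{-2})$.

For that primary, put $\phi=\pi+i\chi+2\pi n+y/\sqrt G$ and
$$\tau=i\big(\xi-\xi_*+t(\pi+i\chi)-t(i\chi)\big),\qquad\operatorname{Re}\tau\ge1 .$$
For fixed $n$ and $y$, (7.2) and (7.3) give
$$G(z_j-z_0)\to\tau+2\pi in+d_\alpha y^2/4 .$$
Also $t'(\phi)\to2$ and $G\dot z_0\to-i$, while $r_0/G$ tends to a nonzero constant.

After multiplication by $G$, the integrand in the variables $(n,y)$ is bounded by $C(1+|n|+y^2)^{-5/2}$. By dominated convergence, for some nonzero constants $c',c''$,
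$$Gf''\to c'\sum_{n\in\mathbb Z}\int_{\mathbb R}\frac{dy}{(\tau+2\pi in+d_\alpha y^2/4)^{5/2}}=c''\sum_{n\in\mathbb Z}\frac1{(\tau+2\pi in)^2}=c''\sum_{k\ge1}ke^{-k\tau}.$$
The convergence is locally uniform in $\tau$.

Integrate twice. The identity $f\circ P=f$ excludes a linear term. So, after subtracting a constant, $Gf$ converges to $-c''\sum_{k\ge1}k^{-1}e^{-k\tau}$, whose first harmonic is nonzero.

By Lemma 6, $\zeta$ is a translation up to $o(1)$ in this region, and $\operatorname{Im}\zeta=G^3/3-d_\alpha G+O(\ell)$ there. Computing $F_1$ on a horizontal circle in this region gives
$$|F_1|\ge G^{-C}e^{-G^3/3+d_\alpha G}.$$
With (7.12), this completes the proof of (S5) and of Theorem 3. ∎

## 8. Appendix

Here lengths, times and energies are measured in units $G^2$, $G^3$ and $G^{-2}$. In these units $|\nabla\Xi|\asymp1$, and $|D_z^kV|\le CG^{-4}r^{-3-k}$ for $k\le2$ and $r\ge1/4$.

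### 8.1 End of the proof of Lemma 1

First take $V=0$. At $\xi=h^-=0$, the radius determines $G$, the radial velocity determines $\xi$, the polar angle then determines $\alpha$, and the tangential velocity determines $h^-$. So the map of Lemma 1 is a diffeomorphism, with uniform bounds in the scaled variables.

By Lemma 5, the true map differs from this Kepler map by $O(G^{-4}\log G)$. Compose it with the inverse of the Kepler map. In the variables $(\xi,\alpha,G,G^2h^-)$, taken in the original units, the result is the identity plus $O(G^{-1}\log G)$ on complex polydiscs of fixed size. By Cauchy's estimate it is $C^1$-close to the identity. This proves Lemma 1.

The same comparison shows that $\mathcal N$ contains every state on the section that is $o(1)$-close to the pericenter of a parabola and is within unscaled time $15$ of its own pericenter. For such a state, the unscaled $\xi$ is the time since pericenter, up to $o(1)$. ∎

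### 8.2 Proof of Theorem 4

Let $h$ be the scaled value of $h^+$. At first we assume only $0<|h|\le c$. Put $d=z-z^+$, so that $d(0)=0$ and $|\dot d(0)|\le C|h|$.

On the parabola, $2r^{-3}\sim\frac49t^{-2}$. So, as long as $|d|\le r/100$, we have $|\ddot d|\le\frac34t^{-2}|d|$ for $t\ge C$, and $|\ddot d|\le C|d|$ for smaller $t$. By comparison,
$$|d|\le C|h|(1+t)^{3/2},\qquad|\dot d|\le C|h|(1+t)^{1/2}.$$
These bounds persist up to $t_1=1/|h|$, where $r\asymp|h|^{-2/3}$.

The Kepler integrals $K$, $\mathcal G$ and $\mathbf e=-i\mathcal G\dot z-z/r$ satisfy
$$\dot K=\nabla V\cdot\dot z,\qquad\dot{\mathcal G}=z\wedge\nabla V,\qquad\dot{\mathbf e}=-i\dot{\mathcal G}\dot z-i\mathcal G\nabla V .$$
On $[0,t_1]$, the right sides along $z$ and along $z^+$ differ by at most $CG^{-4}|h|(1+t)^{-7/6}$, which is integrable. Initially the values of $K$ differ by $h(1+o(1)+O(h))$, and the other integrals differ by $O(h)$.

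Now let $C\le R\le c/|h|$. In the region $r\ge R$ we have $\ddot r\le-r^{-2}/2$ and $|\dot z|\le CR^{-1/2}$, as long as $|K|\le1/R$ and $\mathcal G$ is bounded. Hence $\int r^{-2}dt\le CR^{-1/2}$ during a stay in this region. During that stay,
$$K\text{ varies by }O(G^{-4}R^{-3}),\qquad\mathcal G\text{ and }\mathbf e\text{ vary by }O(G^{-4}R^{-3/2}).\tag{8.1}$$
These bounds in turn preserve the assumptions on $K$ and $\mathcal G$.

Apply (8.1) with $R\asymp|h|^{-2/3}$ to both $z$ and $z^+$. Along $z^+$, the triple $(K,\mathcal G,\mathbf e)$ tends to $(0,1,-e^{i\alpha^+})$. So along $z$, throughout its stay in this far region,
$$K=h\big(1+o(1)+O(h)\big),\qquad\mathcal G=1+O(h),\qquad\mathbf e=-e^{i\alpha^+}+O(h).\tag{8.2}$$

If $h>0$, the orbit escapes. If $h=0$, it is $z^+$. If $h<0$, it has a single apocenter, at $r\asymp|h|^{-1}$, and returns after a time comparable to $|h|^{-3/2}$.

Now assume $-e^{-G}\le h^+<0$. By (8.1) with constant $R$, and since the time spent in $r\le R$ is bounded, the Kepler integrals vary by $O(G^{-4})$ during the whole excursion. This shows that the excursion is at level $G$. The same estimate applies to $z^+$.

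The orbit reaches a nondegenerate pericenter close to that of the parabola with data $a^+$. So $\tau$ is continuous. By Section 8.1, $x'\in\mathcal N$ and $\xi(x')$ is as stated.

Apply the preceding argument backward in time from $x'$, with $h^-(x')$ in place of $h^+$. The backward orbit does not escape, so $h^-(x')<0$. Both versions of (8.2) hold at the apocenter. Comparing them gives the bounds on $h^-(x')$ and $a^-(x')$.

Finally, return to the original units. During the excursion, $r\ge c(1+\min(t,\tau-t))^{2/3}$ for $0\le t\le\tau$. A solution $d$ of the variational equation satisfies $|\ddot d|\le Cr^{-3}|d|$. Apply Gronwall's inequality on each half of the excursion to
$$|\dot d|+\frac{|d|}{1+\min(t,\tau-t)}.$$
This gives $\|D\Phi_t\|\le\tau^C$. ∎
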